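\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}\newcommand{\IB}{\mathbb{B}}
\newcommand{\IC}{\mathbb{C}}\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}\newcommand{\IK}{\mathbb{K}}
\newcommand{\IP}{\mathbb{P}}\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IS}{\mathbb{S}}\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ba}{\mathbf{a}}\newcommand{\bd}{\mathbf{d}}
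\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\wh}{\widehat}\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}\newcommand{\Si}{\Sigma}
\newcommand{\Yb}{\overline{Y}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\newcommand{\bPic}{\mathbf{Pic}}

\begin{document}
\title{A Torelli theorem for simply-laced isomonodromy systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boalch attached isomonodromy systems to a class of Kac--Moody Dynkin
diagrams and showed that the Weyl group gives isomorphisms between them.
The converse will be proved here. For systems of order at least four,
with indivisible dimension vector and very general parameters, every
algebraic correspondence between two nontrivial systems is composed of
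Boalch's symmetries and the classical ones. Thus the minimal Dynkin
diagram is an invariant of the nonlinear equations. This follows from a
Torelli theorem for the moduli spaces of meromorphic connections, which
is proved by reduction modulo $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is concerned with deciding when two isomonodromy systems are
the same. One nonlinear equation will usually have many Lax pairs, with
different ranks and different poles, so the linear problem is a poor label
for it. For the Painlev\'e equations a good label is known from the work
of Okamoto and Sakai \cite{Sakai}: it is an affine Dynkin diagram.

In \cite{slims} Boalch extended this picture to arbitrary order. He
attached an isomonodromy system to each ``supernova graph'' carrying some
data. These systems include the Schlesinger, Garnier and
Jimbo--Miwa--M\^ori--Sato equations and the simply-laced higher
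Painlev\'e systems. He showed that the Kac--Moody Weyl group of the
graph, and a copy of $\SL_2(\IC)$, yield isomorphisms between them, and he
proposed the graphs as a means of classification (\cite{slims} \S1.1).

Such results give only half of a classification. They leave open the
possibility that systems with inequivalent graphs are related by a change
of variables which has nothing to do with the linear problem, or that a
system has symmetries nobody has yet found. We will show that for very
general parameters neither happens, even if the change of variables is
allowed to be a multivalued algebraic one.

\subsection{Earlier work and related viewpoints}\

1) Linear data have been classified up to Fourier--Laplace transforms and
twists in many cases, see e.g.\ \cite{HO,KNS,Doucot1,Doucot2}. Less is
known about telling the resulting nonlinear equations apart. Nonlinear
Galois theory does not separate even the generic Painlev\'e equations
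(cf.\ \cite{CD}). In order four, the autonomous limits have been studied
through their spectral curves in \cite{NR}.

2) In order two the moduli spaces are open rational surfaces and their
isomorphisms can be found from the theory of surfaces. This was done by
Arinkin--Lysenko \cite{AL} for Painlev\'e VI (see \cite{Sakai} for the
other surfaces), and Theorem \ref{thm: torelli} below is the analogue of
their result in higher dimensions. Torelli theorems are also known for
connections on curves of higher genus \cite{BM}. There the Jacobian of
the curve is found in the cohomology of the moduli space, which gives no
information in genus zero.

3) Our method rests on the fact that in characteristic $p$ a moduli space
of connections is a twisted form of a Hitchin system \cite{LP,BB,Groech}.
(See \cite{LL} for another use of $p$-curvature in the study of
isomonodromy.) The idea of bounding degrees uniformly in $p$, so as to
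obtain a symplectic map in characteristic zero, is taken from work on the
Weyl algebra by Tsuchimoto \cite{Tsu} and Belov-Kanel--Kontsevich
\cite{BK,Kont}. The use of a Brauer class to detect the symplectic form
also comes from \cite{BK}. The spectral surfaces we use are of a
familiar kind \cite{Rains,Szabo}.

\subsection{Summary of the results}

It is convenient to present the data of \cite{slims} as follows. Take
distinct affine lines $\ell_i$ ($i\in I$) in the plane with coordinates
$z,y$ and area form $\omega=dz\wedge dy$. Parallelism gives a partition
$I=\bigsqcup_{j\in J}I_j$, and if no line is vertical we write
\[
\ell_i:\quad y=a_jz+t_i\qquad(i\in I_j).
\]
Join $i$ to $i'$ whenever $\ell_i$ meets $\ell_{i'}$, and glue a leg to
each node of this complete multipartite graph. The result is a supernova
graph $\wh\cG$, with nodes $\wh I=\{(i,l)\mid i\in I,\ 1\le l\le w_i\}$,
where $(i,1)$ is the node $i$. Its root lattice $\IZ^{\wh I}$ has simple
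roots $\eps_k$ and Cartan form $(\ ,\ )$. A \emph{datum} consists of such
lines and legs, a dimension vector $\bd\in\IZ^{\wh I}$, and parameters
$\bla\in\IC^{\wh I}$ with $\bla\cdot\bd=0$.

A datum determines a moduli space $\cM$ of meromorphic connections, of
dimension $2g=2-(\bd,\bd)$. The connections on trivial bundles form an
open subset $\cM^*$, which is a quiver variety. If the slopes $\ba$ are
fixed and the times $t=(t_i)$ vary in
$\IB=\prod_j(\IC^{I_j}\setminus\text{diagonals})$, the spaces $\cM$ form
a bundle over $\IB$ with a flat nonlinear connection. Its restriction to
$\cM^*\times\IB$ is the isomonodromy system of \cite{slims}.

The parameters will be called \emph{generic} if $\bla\cdot\beta$ is
transcendental for all $\beta\in\IZ^{\wh I}\setminus\IZ\bd$. This forces
$\bd$ to be indivisible. They are \emph{very general} if moreover
$\IQ(\ba,\bla)$ has transcendence degree $|\wh I|-1$ over $\IQ(\ba)$.
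\emph{We assume throughout that $g\ge2$.}

A datum is \emph{minimal} if $d_k>0$ and $(\bd,\eps_k)\le0$ for all
nodes $k$. If $\wh\cG$ is a star, with central node $0\in I$, we also ask
that $w_0\ge2$, so that one of its arms is the leg at $0$. Any nonempty
system with generic parameters can be made minimal, by reflections and (for
a star) a M\"obius transformation. The following operations take minimal
data to minimal data, and give birational maps between the moduli spaces
respecting isomonodromy. They are recalled in \S\ref{ssn: standard}.

\begin{itemize}
\item[S1)] Affine maps of the plane with determinant $\pm1$, which
multiply $\bla$ by the determinant, and relabellings of the lines.
\item[S2)] The reflections at nodes $k$ with $(\bd,\eps_k)=0$. These
generate the stabiliser $W_\bd$ of $\bd$ in the Weyl group.
\item[S3)] For stars, M\"obius transformations of Fuchsian systems.
\item[S4)] Schlesinger transformations, which add an integer vector to
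$\bla$.
\end{itemize}

\noindent
A composite of these will be called a \emph{standard map}.

By a \emph{correspondence} between two isomonodromy systems we mean a
variety $\IS$ with dominant maps to both spaces of times, together with an
irreducible closed subvariety $\Gamma\subset\cM^*\times\cM'^*\times\IS$.
We require that $\Gamma$ be tangent to the product of the two pulled-back
connections, and be dominant and generically finite over both
$\cM^*\times\IS$ and $\cM'^*\times\IS$. In other words, after an algebraic
change of the times, the general solution of each system is an algebraic
function of the general solution of the other.

\begin{thm}\label{thm: main}
Consider two minimal systems with very general parameters, and suppose
neither graph is a star with three arms (such systems are trivial).

$\bullet$ If $\Gamma$ is a correspondence between them, then for general
$s\in\IS$ each component of the fibre $\Gamma_s$ is the graph of a
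standard map.

$\bullet$ Consequently a correspondence exists if and only if there is an
isomorphism of graphs $\wh\cG\cong\wh\cG'$ under which
\[
\bd'=\bd,\qquad \bla'\in\pm W_\bd\,\bla+\IZ^{\wh I},
\]
and $\ba'$ is a M\"obius transform of $\ba$. (The last condition is empty
if $|J|\le3$.)
\end{thm}

Most of the work goes into the next result. It concerns a single fibre,
holds for all values of the times, and makes no assumption about the
symplectic forms. A birational map is an \emph{isomorphism in codimension
one} if it identifies open subsets whose complements have codimension at
least two.

\begin{thm}\label{thm: torelli}
Let $\cM,\cM'$ be the moduli spaces of two minimal data with generic
parameters. A birational map $\cM\dashrightarrow\cM'$ is an isomorphism in
codimension one if and only if it is standard.
\end{thm}

Thus the algebraic variety $\cM$ knows its graph, its dimension vector,
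its parameters and its times, up to the operations S1--S4. By contrast the
complex manifold $\cM$ and the algebraic variety $\cM^*$ are both
independent of the times. Special parameters, divisible dimension vectors
and systems which are not simply-laced will not be treated.

\subsection{Prototype: a connection of rank one}

Let $f=az+t+\xi/z$. In characteristic $p>2$, Jacobson's formula gives the
identity
\begin{equation}\label{eq: jacobson}
(f-\partial_z)^p=f^p+\partial_z^{p-1}(f)
=a^pz^p+t^p+\frac{\xi^p-\xi}{z^p}
\end{equation}
between operators on rational functions. The right-hand side has the same
shape as $f$, in the variable $z^p$. It remembers $a$ and $t$, and it
remembers $\xi$ modulo the integers, which is just the information
appearing in the theorems.

In higher rank the same operation attaches a spectral curve to each
connection, and the resulting map from the reduction of $\cM$ is proper.
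So it is preserved by any isomorphism. Its generic fibre is a torsor under
a Jacobian, from which the classical Torelli theorem recovers the generic
spectral curve. The order of this torsor is divisible by $p$. We use that
twice, first to bound some degrees independently of $p$ and then to
reconstruct the surface containing the spectral curves. The Dynkin diagram
is then read from the boundary of the surface.

\section{Moduli spaces and standard maps}

Fix a minimal datum with generic parameters. By the $\SL_2(\IC)$ symmetry
of \cite{slims} we may suppose that no line is vertical. For a node
$k=(i,l)$ with $i\in I_j$ put
\[
\xi_k=\lambda_{i1}+\cdots+\lambda_{il},\qquad
m_k=d_{il}-d_{i,l+1},\qquad
\theta_k=\Bigl(a_jz+t_i+\frac{\xi_k}{z}\Bigr)dz,
\]
where $d_{i,w_i+1}=0$. The $m_k$ are positive (by minimality) and have no
common factor, and $\sum m_k\xi_k=\bla\cdot\bd=0$. Write $r=\sum m_k$ and
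$u=1/z$.

Let $\cM$ be the moduli space of pairs $(\cV,\nabla)$, where $\cV$ is a
bundle of rank $r$ and degree zero on $\IP^1$, and $\nabla$ is a
connection with a pole only at $\infty$, taking the form
\begin{equation}\label{eq: local}
d-\bigoplus_k\theta_k\Id_{m_k}+\text{holomorphic terms}
\end{equation}
in some local trivialisation. Since the $\xi_k$ on any one leg are
distinct modulo the integers, the completion of $\cV$ at $\infty$ splits
uniquely as $\bigoplus\wh\cV_k$, with $\nabla+\theta_k$ nonsingular on
$\wh\cV_k$. By \cite{slims} \S\S9--10 the open subset $\cM^*$ where $\cV$
is trivial is the quiver variety of $(\wh\cG,\bla,\bd)$, and it is
nonempty.

\begin{prop}\label{prop: M}
The space $\cM$ is a smooth quasi-projective symplectic variety of pure
dimension $2g$, carrying a universal family. The subset $\cM^*$ is
connected and simply-connected.
\end{prop}

\begin{proof}
The multiplicities $m_k'$ of a subconnection satisfy
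$\sum m_k'\xi_k\in\IZ$, so all our connections are irreducible. Stable
connections with a pole of order at most three have a quasi-projective
moduli space (\cite{Simpson} Theorem 4.7). In it $\cM$ is defined by
asking that the polar part lie in a fixed orbit of $\GL_r(\IC[u]/u^3)$.
This orbit is closed, as one sees by block-diagonalising the three
semisimple coefficients in turn. There is a universal family because the
ranks $m_k$ have no common factor. Deformations are governed by the usual
complex $\End\cV\to\nabla(\End\cV)+\End\cV\otimes\Omega^1$, which is
self-dual up to quasi-isomorphism. So the obstruction space is detected by
the trace, the obstructions vanish, and $\cM$ is smooth and symplectic.
The Euler characteristic of the complex is the same at all points, so the
dimension is that of $\cM^*$.

The variety $\cM^*$ is irreducible by \cite{CB} Theorem 1.2. Orient
$\wh\cG$ without oriented cycles. Since $\bd$ is in the fundamental region
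and $(\bd,\bd)<0$, it is a Schur root \cite{Kac}. Hence a general
representation of this quiver is stable for some stability condition
\cite{Schofield}, which we may perturb to a generic one. As $\bd$ is
indivisible, the stable representations have a smooth projective moduli
space \cite{King}. It is unirational, and so simply-connected
\cite{Serre1}. An affine bundle over it is a Zariski open subset of
$\cM^*$ (\cite{CB} \S3), and the last claim follows.
\end{proof}

We will see in Proposition \ref{prop: h} that $\cM$ is irreducible. Thus
$\cM^*$ is dense, and $\cM$ is simply-connected too.

\subsection{Standard maps}\label{ssn: standard}

The maps S1--S3 are isomorphisms between the spaces $\cM^*$, and each has
an underlying birational map of the plane.

S1) A point $\nabla=d-A(z)dz$ of $\cM^*$ is a module over the Weyl algebra,
with $y$ acting as $-\nabla_{\partial_z}$. The affine maps of determinant
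one act on the Weyl algebra and hence on these modules (\cite{slims} \S2).
The map $(z,y)\mapsto(z,-y)$ acts by passing to the dual connection.

S2) The reflection at $(i,l)$ with $l\ge2$ exchanges $\xi_{i,l-1}$ and
$\xi_{il}$, and does nothing to the connection or the plane. For the
reflection at $(i,1)$, use S1 to make $\ell_i$ the vertical line $z=t_i$.
Away from the vertical lines the module is then a connection, with a simple
pole at $t_i$. The reflection adds the scalar $\xi_{i1}$ to its residue
there (\cite{slims} \S9). The map of the plane is
$y\mapsto y+\xi_{i1}/(z-t_i)$.

S3) If $\wh\cG$ is a star, use S1 to make $\ell_0$ the line $y=0$ and all
the other lines vertical. Then $\cM^*$ is a space of Fuchsian systems, with
one pole for each arm, the leg at $0$ corresponding to $z=\infty$. Apply
$z\mapsto1/(z-t_i)$, and shift the residue at the new finite pole by a
scalar so that its first eigenvalue is zero. This exchanges the roles of
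two arms. The map of the plane is the cotangent lift, followed by the
corresponding translation of $y$.

S4) For $n\in\IZ^{\wh I}$ let $S_n$ be the operation replacing each
$\wh\cV_k$ by $u^{n_k}\wh\cV_k$. It adds $n_k$ to $\xi_k$ and lowers the
degree by $\sum n_km_k$. When $\sum n_km_k=0$ it is an isomorphism between
moduli spaces. In that case consider the line bundles
\[
\Theta=\det R\Gamma(\IP^1,\cV(-1))^{-1},\qquad
\cL_n=\bigotimes_k\det(\wh\cV_k/u\wh\cV_k)^{n_k}
\]
on $\cM$. Since the determinant of cohomology is multiplicative in exact
sequences,
\begin{equation}\label{eq: theta}
S_n^*\Theta\cong\Theta\otimes\cL_n.
\end{equation}

\section{Spectral surfaces}\label{sn: surfaces}

In this section and the next the ground field $\IK$ is any algebraically
closed field of characteristic zero. The data are minimal, and in place of
genericity we assume only that
\begin{equation}\label{eq: star}
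\bla\cdot\beta\ne0\quad\text{for all }\beta\in\IZ^{\wh I}\setminus\IZ\bd.
\end{equation}

Start with $\IP^2$ and its line at infinity $L$, and blow up in three
stages. First blow up the points $a_j\in L$, giving curves $F_j$. Next blow
up the point where $\ell_i$ meets $F_j$, giving a curve $F_i$ with
coordinate $z(y-a_jz-t_i)$. Last blow up the points $\xi_{il}$ of $F_i$,
giving curves $E_{il}$. Call the result $\Yb$, and keep the same names for
strict transforms. Put
\[
Z=L\cup\bigcup F_j\cup\bigcup F_i,\qquad Y=\Yb\setminus Z.
\]
The boundary $Z$ is a tree of rational curves, and
\begin{equation}\label{eq: boundary}
\begin{gathered}
-\operatorname{div}\omega=3L+2\sum F_j+\sum F_i,\\
L^2=1-|J|,\qquad F_j^2=-1-|I_j|,\qquad F_i^2=-1-w_i.
\end{gathered}
\end{equation}
The surface $Y$ is covered by the original plane and one further plane for
each node $k=(i,l)$, with coordinates
\begin{equation}\label{eq: chart}
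u=1/z,\qquad \eta_k=z^2(y-a_jz-t_i-\xi_k/z),
\end{equation}
in which $E_k$ is the line $u=0$.

\subsection{The root lattice}

Write $\langle\ ,\ \rangle$ for the intersection form and let
$Q\subset\Pic\Yb$ be the orthogonal complement of the components of $Z$.
These components and the $E_k$ form a basis of $\Pic\Yb$, so a class in
$Q$ is determined by its intersections with the $E_k$. Let $E_{i0}$ be the
strict transform of $\ell_i$. As no $\xi_k$ vanishes, the $E_{il}$ with
$l\ge0$ are $(-1)$-curves meeting $Z$ only in $F_i$. They are disjoint,
except that $E_{i0}$ meets $E_{i'0}$ when the lines do. Hence the classes
\[
\eps_{il}=E_{i,l-1}-E_{il}\in Q,\qquad
\Lambda_{il}=E_{il}+E_{i,l+1}+\cdots+E_{iw_i}
\]
satisfy $\langle\eps_k,\eps_{k'}\rangle=-(\eps_k,\eps_{k'})$ and
$\langle\Lambda_k,\eps_{k'}\rangle=\delta_{kk'}$. This identifies $Q$ with
the root lattice. In particular $\bd$ is a divisor class, with
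\[
\langle\bd,\bd\rangle=2g-2>0,\qquad\langle\bd,E_k\rangle=m_k,\qquad
\langle\bd,\eps_k\rangle\ge0.
\]
Let $Q_+$ be the set of nonnegative combinations of the simple roots.

\begin{lem}\label{lem: positive}
Any $(-1)$-curve $E\not\subset Z$ meets $Z$ just once, in some $F_i$. If
$\Lambda$ is a sum of $w_i-l+1$ distinct such curves, all meeting $F_i$,
then $\Lambda-\Lambda_{il}\in Q_+$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq: boundary}, since
$\langle-K_{\Yb},E\rangle=1$. For the second, cancel the curves common to
$\Lambda$ and $\Lambda_{il}$ and pair off the rest. It suffices to treat
$E-E_{il'}$, where $l'\ge l$ and $E$ does not occur in $\Lambda_{il}$. If
$E=E_{il''}$ then $l''<l'$ and the difference is a sum of simple roots.
Otherwise the difference is a class in $Q$ meeting every $E_k$, and so
every $\Lambda_k$, nonnegatively.
\end{proof}

\subsection{Spectral curves}

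A \emph{spectral curve} is a member of the linear system $|\bd|$ which is
disjoint from $Z$.

\begin{prop}\label{prop: curves}
1) The spectral curves are integral, of arithmetic genus $g$. They form an
affine space $\IH$ of dimension $g$, the complement of a hyperplane in
$|\bd|$.

2) The system $|\bd|$ has no base points. A general member is smooth and
transverse to the $E_k$, and $|\bd|$ cuts out its canonical system.

3) The only irreducible curves orthogonal to $\bd$ are the components of
$Z$.
\end{prop}

\begin{proof}
By \cite{slims} \S10 there is a polynomial matrix $A(z)$ such that the
polar part of $A(z)dz$ at $\infty$ is conjugate to
$\bigoplus\theta_k\Id_{m_k}$. On block-diagonalising it there, one sees
that the closure in $Y$ of $\det(y-A(z))=0$ is a spectral curve. If
$\Si\subset Y$ is any complete irreducible curve, the residue theorem for
$y\,dz$ gives $\bla\cdot[\Si]=\sum\xi_k\langle\Si,E_k\rangle=0$. So
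$[\Si]\in\IZ\bd$, and spectral curves are integral. As $Z$ is connected
and orthogonal to $\bd$, any member of $|\bd|$ meeting $Z$ contains it.
Such members form a hyperplane.

For a spectral curve $\Si$, adjunction shows that $\cO(\Si)|_\Si$ is the
dualising sheaf. This is globally generated because $\Si$ is integral and
Gorenstein of positive genus \cite{Hartshorne}. Its sections lift to $\Yb$
because $H^1(\cO_{\Yb})=0$. This gives the dimension and, with Bertini's
theorem, part 2).

Suppose $E\not\subset Z$ is irreducible and orthogonal to $\bd$. Then
$E^2<0$ by the Hodge index theorem. So $[E]\notin\IZ\bd$ and $E$ meets
$Z$, which makes it a $(-1)$-curve. Lemma \ref{lem: positive} with $l=w_i$
now gives $\langle\bd,E\rangle\ge m_{iw_i}>0$, a contradiction.
\end{proof}

Let $\cC\subset Y\times\IH$ be the universal spectral curve, let $K$ be the
function field of $\IH$, and let $\Si_K$ be the generic fibre of
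$\cC\to\IH$. The proof of the next result uses only the conclusions of
Proposition \ref{prop: curves}. So it is valid in any characteristic in
which they hold.

\begin{prop}\label{prop: generic}
1) The group $\Pic\Si_K$ is freely generated by the divisors cut by the
$E_k$. In particular $\Si_K$ has a divisor of degree one.

2) The variety $\cC\times_\IH\cC$ is rational, and the only endomorphisms
of $\Jac\Si_K$ defined over $K$ are the integers.
\end{prop}

\begin{proof}
Let $\varphi:\Yb\to\IP^g$ be the map given by $|\bd|$. The spectral curves
through $x\in Y$ form an affine hyperplane in $\IH$, unless
$\varphi(x)=\varphi(Z)$, which happens for only finitely many $x$. So $\cC$
is an affine bundle over the complement of a finite subset of $Y$, and
$\Pic\cC=\Pic Y=\bigoplus\IZ E_k$. The fibres of $\cC\to\IH$ are integral,
so vertical divisors are principal. This proves 1).

Similarly, away from the locus $\varphi(x_1)=\varphi(x_2)$, the variety
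$\cC\times_\IH\cC$ is an affine bundle over an open subset of $Y\times Y$.
So it is rational. On $\Si_K\times\Si_K$ this locus consists of the
diagonal and, if there is one, the graph of the hyperelliptic involution.
These curves therefore generate $\Pic(\Si_K\times\Si_K)$ modulo pull-backs
from the factors. This quotient is $\End_K(\Jac\Si_K)$, as there is a
divisor of degree one, and the two curves act as $\pm1$.
\end{proof}

\section{Isomorphisms between spectral surfaces}\label{sn: surfisos}

The plane maps underlying S1--S3 extend to isomorphisms between the
surfaces $Y$, preserving the spectral curves. For S2 they extend to $\Yb$
and preserve each component of $Z$. (The map at $(i,1)$ is the quadratic
transformation based at the three infinitely near points $a_j,t_i,\xi_{i1}$.)
The effect of the reflection at $(i,l)$ is then to exchange the names of
$E_{i,l-1}$ and $E_{il}$, keeping the other $E_k$. So the new simple roots
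are the images of the old ones under the reflection of $Q$ in $\eps_{il}$.

\begin{prop}\label{prop: surfisos}
Let $\sigma:Y\dashrightarrow Y'$ be a birational map with
$\sigma^*\omega'=\pm\omega$, which induces a birational map between the
two families of spectral curves. Then $\sigma$ is the composite of at most
one map of type S3, some maps of type S2, and a map of type S1.
\end{prop}

\begin{proof}
Both linear systems are free of base points, so they pull back to the same
system on a common resolution. Hence $\sigma$ identifies the Stein
factorisations of $\varphi$ and $\varphi'$. By Proposition
\ref{prop: curves} these are the normal surfaces obtained by contracting
$Z$ and $Z'$, each to a singular point. So $\sigma$ also identifies their
minimal resolutions with normal crossing boundary. By
\eqref{eq: boundary} there are three possibilities for this resolution.

i) If $|J|\ge3$ it is $\Yb$.

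ii) If $|J|=2$ and both parts have at least two elements, it is obtained by
contracting $L$. Then $\omega$ has two double poles, and $\Yb$ is recovered
by blowing up their intersection.

iii) If $\wh\cG$ is a star, with parts $I_j=\{0\}$ and $I_{j'}$, it is
obtained by contracting $L$ and then $F_j$. Then $\omega$ has a double pole
along $F_{j'}$, which meets one simple pole for each arm. We recover $\Yb$
by two blow-ups of nodes of the boundary, once we know which simple pole is
$F_0$.

The cases are distinguished by the divisor of $\omega$. In case iii) we
apply a map of type S3 so that $\sigma$ takes $F_0$ to $F_0'$. Then in all
cases $\sigma$ is an isomorphism $\Yb\to\Yb'$, matching the boundary
components with their multiplicities and self-intersections. This
identifies the two graphs. We now regard the $E_k$ and the $E_k'$ as two
systems of curves on one surface. Lemma \ref{lem: positive} gives
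\begin{equation}\label{eq: both}
\Lambda_k'-\Lambda_k\in Q_+,\qquad\Lambda_k-\Lambda_k'\in Q_+'
\qquad\text{for all }k.
\end{equation}

Let $\bd$ be the common class of the spectral curves, and put
$\rho=\bd+c\sum\Lambda_k'$ with $c>0$ small. Then
$\langle\rho,\eps_k'\rangle>0$ for all $k$. The roots $\eps_k$ orthogonal
to $\bd$ span a definite lattice, by the Hodge index theorem, so $W_\bd$ is
a finite Weyl group. After applying maps of type S2 we may therefore assume
$\langle\rho,\eps_k\rangle\ge0$ for these roots. The same holds for the
other simple roots because $c$ is small. Now \eqref{eq: both} shows that
$\langle\rho,\Lambda_k-\Lambda_k'\rangle$ is both $\le0$ and $\ge0$. As
$\rho$ is positive on $Q_+'\setminus\{0\}$, we get $\Lambda_k=\Lambda_k'$.
Thus $E_k=E_k'$ for all $k$.

Blowing down the $E_k$, $F_i$ and $F_j$, we see that $\sigma$ comes from an
automorphism of $\IP^2$ preserving $L$. This is an affine map of
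determinant $\pm1$, which takes the points blown up for one datum to those
for the other.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p}}\label{sn: modp}

\subsection{Conventions}

Let $\IK_0\subset\IC$ be an algebraically closed field, with finite
transcendence basis $x_1,\dots,x_s$, over which all the data and maps under
discussion are defined. Let $\Bbbk_p$ be an algebraic closure of
$\IF_p(x_1,\dots,x_s)$. Fix a nonprincipal ultrafilter on the set of
primes; ``almost all $p$'' will mean all $p$ in some member of it. The
ultraproduct $\IK$ of the $\Bbbk_p$ is algebraically closed of
characteristic zero. Extend the evident embedding
$\IQ(x_1,\dots,x_s)\subset\IK$ to $\IK_0$.

Any variety or map $X$ over $\IK$ has reductions $X_p$ over $\Bbbk_p$ for
almost all $p$, which share its constructible properties. Conversely a
sequence of rational maps or forms on the $X_p$ comes from one over $\IK$
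provided their degrees are bounded. All statements about reductions will be
understood to hold for almost all $p$.

Given a minimal datum over $\IK_0$ with generic parameters, define the
\emph{twisted datum} over $\IK$ to have the same graph and dimension
vector, and
\[
\wt a_j=(a_j^p)_p,\qquad\wt t_i=(t_i^p)_p,\qquad
\wt\lambda_k=(\lambda_k^p-\lambda_k)_p.
\]
A transcendental element of $\IK_0$ belongs to a transcendence basis, so
its reductions do not lie in $\IF_p$. Hence the twisted datum satisfies
\eqref{eq: star}. In this section and the next $\cM$ refers to the original
datum, whereas $Y,\IH,\cC$ refer to the twisted one, and
$K=\Bbbk_p(\IH_p)$. Propositions \ref{prop: curves} and
\ref{prop: generic} hold for $Y_p$.

The stable connections of the form \eqref{eq: local} make up a stack of
finite type over a finitely generated subring of $\IK_0$, since their
splitting types are bounded. So $\cM_p$ is the moduli space of such
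connections over $\Bbbk_p$.

\subsection{The \texorpdfstring{$p$}{p}-curvature fibration}

Write $\bPic$ for the Picard scheme of $\Si_K$. The Brauer group of a
proper curve over a separably closed field vanishes \cite{Brauer}, so the
Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq: HS}
\Br K\longrightarrow\Br\Si_K\stackrel{\delta}{\longrightarrow}
H^1(K,\bPic).
\end{equation}
Here $\delta$ takes an Azumaya algebra to the torsor of its splittings.
Appendix \ref{apx} recalls how a rational one-form $\alpha$ determines a
Brauer class $[\alpha]$, killed by $p$.

\begin{prop}\label{prop: h}
1) The $p$-curvature defines a proper map $h:\cM_p\to\IH_p$ whose fibres
are irreducible of dimension $g$. In particular $\cM$ is irreducible.

2) The connections of all degrees with spectral curve $\Si_K$ form a torsor
under $\bPic$, with class $\delta[y\,dz]$. This class has order $p$. The
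generic fibre $\cT$ of $h$ is one component of this torsor.

3) Tensoring by $\cO(-E_k)$ acts on this torsor as the Schlesinger
transformation replacing $\wh\cV_k$ by $u^p\wh\cV_k$.

4) If $n\neq0$ and $\sum n_km_k=0$, then $\cL_n$ is nontrivial on $\cT$.
\end{prop}

\begin{proof}
Read the formulae \eqref{eq: chart} in the localised Weyl algebra, with
$[z,y]=1$. Then $u,\eta_k$ generate another Weyl algebra. These algebras
are Azumaya of degree $p$ over their centres, which are generated by
$z^p,y^p$ and by $u^p,\eta_k^p$. By \eqref{eq: jacobson} and the
$p$-linearity of $p$-curvature, the central generators are related by the
formulae \eqref{eq: chart} for the twisted datum. So the algebras glue to
an Azumaya algebra $\cD$ on $Y_p$, whose class is $[y\,dz]$ in the
coordinates of $Y_p$.

The splitting $\bigoplus\wh\cV_k$ exists modulo $p$, since the $\xi_k$ on
each leg are distinct modulo $\IF_p$. Let $y$ act as
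$-\nabla_{\partial_z}$. To say that $\nabla+\theta_k$ is nonsingular on
$\wh\cV_k$ is to say that $\eta_k$ preserves $\wh\cV_k$. Thus a connection
of the form \eqref{eq: local}, of any degree, is the same as a coherent
$\cD$-module of pure dimension one whose support cycle is $p$ times a
spectral curve $\Si$. The equation of $\Si$ is the characteristic
polynomial of $y^p$ acting on $\cV$, and this defines $h$. Since $\Si$ is
integral, the connection has no proper subconnection and is stable.

Over an algebraically closed field $\cD$ splits on $\Si$. By Morita
equivalence our modules then correspond to torsion-free sheaves of rank one
on $\Si$. Raising the degree of the sheaf by one raises $\deg\cV$ by $p$,
and $\deg\cV\equiv0\bmod p$ by the residue theorem. So the fibre of $h$ is
a compactified Jacobian of an integral locally planar curve. It is
irreducible of dimension $g$ by \cite{AIK}. As $\cM_p$ has pure dimension
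$2g$ it is irreducible, and then so is $\cM$.

For properness we argue as in \cite{LP}. Take a connection over the
fraction field of a discrete valuation ring $R$, such that the
characteristic polynomial of $y^p$ has coefficients in $R[z]$. Let $N$ be
any lattice at the generic point of the special fibre of $\IP^1_R$. By the
Cayley--Hamilton theorem the lattice $\sum_{e<pr}y^eN$ is preserved by
$y$. It determines a reflexive, hence locally free, extension of $\cV$ to
$\IP^1_R$, to which $\nabla$ extends. The polar part of the limit is in the
required orbit, as that orbit is closed. This proves 1).

On the smooth curve $\Si_K$ our modules are the splittings of $\cD$, which
gives the description in 2). If $\delta[y\,dz]$ were zero then $\omega$
would be pulled back from $\IH$, by Corollary \ref{cor: brauer}. It is not,
since a general spectral curve moves in $Y$. Part 3) holds because $u^p$ is
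a local equation for $E_k$.

For 4), work over an algebraic closure of $K$. Tensoring a module by a line
bundle on $\Si_K$ multiplies $\det(\wh\cV_k/u\wh\cV_k)$ by the product of
the fibres of that bundle at the $m_k$ points of $\Si_K\cap E_k$. So the
autoduality of the Jacobian takes $\cL_n|_\cT$ to the class of
$\pm\sum n_kE_k$. This is nonzero by Proposition \ref{prop: generic}.
\end{proof}

\begin{lem}\label{lem: standard}
Let $\phi:\cM\dashrightarrow\cM'$ be a map of type S1, S2 or S3, and let
$\wt\sigma:\IH\to\IH'$ be induced by the corresponding map for the twisted
data. Then $h'\circ\phi_p=\wt\sigma_p\circ h$. Every standard map is an
isomorphism in codimension one.
\end{lem}

\begin{proof}
The curve $h(\cV,\nabla)$ is the closure of the support of a module over
the Weyl algebra. An affine map of determinant one acts on the centre by
the affine map whose coefficients are the $p$th powers of its own.
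Dualising negates the eigenvalues of the $p$-curvature. For S2 and S3 the
curve is determined by the connection away from its poles. There the claim
follows from \eqref{eq: jacobson} and the naturality of $p$-curvature under
changes of coordinate.

Now $\wt\sigma_p$ is an isomorphism and $h,h'$ are proper. So $\phi_p$ and
its inverse are both defined in codimension one. The ratio of the two
symplectic volume forms is therefore regular, with regular inverse. Hence
neither map contracts a divisor, and the same follows for $\phi$. The maps
S4 are isomorphisms.
\end{proof}

\subsection{Degree estimates}

Fix a projective embedding of $\cM$. Say that a rational function on
$\cM_p$ has degree at most $e$ if it is a ratio of forms of degree $e$. On
a dense open set the universal connection is $d-A(z)dz$, and the matrix of
$y^p$ is a polynomial of degree at most $p$ in the coefficients of $A$. So
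the coordinates of $h$ have degree $O(p)$. The following bound in the
opposite direction is the key to the proof.

\begin{prop}\label{prop: degree}
There is a constant $c$, independent of $p$, with the following property.
If $f$ is a rational function on $\IH_p$ and $f\circ h$ has degree at most
$e$, then $\deg f\le ce/p$.
\end{prop}

\begin{proof}
First we show that $\cT$ has degree at least $p^g$. Put $P=\Jac\Si_K$. By
Proposition \ref{prop: generic}, the class of $\cO(1)|_\cT$ is $n$ times
the principal polarisation for some $n>0$. For $x\in\cT$ let $\cO(1)_x$ be
the pull-back of $\cO(1)$ along $P\to\cT$, $v\mapsto x+v$. Consider the map
\[
\cT\to\Pic^0(P)=P,\qquad x\mapsto\cO(1)_x\otimes[-1]^*\cO(1)_x^{-1}.
\]
It is defined over $K$, and it is equivariant with respect to
multiplication by $2n$. So $2n$ kills the class of $\cT$ in $H^1(K,P)$. The
image of this class in $H^1(K,\bPic)$ has order $p$. Therefore $p$ divides
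$n$, and $\deg\cT=n^gg!\ge p^g$.

Now take a general line $\ell\subset\IH_p$. The closure of $h^{-1}(\ell)$
is a component of the intersection of the closure of $\cM_p$ with $g-1$
hypersurfaces of degree $O(p)$. By B\'ezout's theorem it has degree
$O(p^{g-1})$. Cutting it by $g$ general hyperplanes gives a curve of degree
$O(p^{g-1})$, which maps onto $\ell$ with degree at least $p^g$. On this
curve $f\circ h$ has degree at least $p^g\deg f$ and at most
$e\cdot O(p^{g-1})$.
\end{proof}

\begin{lem}\label{lem: pic}
Reduction modulo $p$ is injective on any given finitely generated subgroup
of $\Pic\cM$.
\end{lem}

\begin{proof}
Choose a smooth projective compactification $\overline\cM$. It is
simply-connected, so $H^1(\cO_{\overline\cM})=0$. Spread it out over a
finitely generated ring, together with its boundary components and
extensions of the generators. We may assume that $H^1(\cO)$ vanishes and
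the boundary components stay irreducible on every geometric fibre. If a
bundle in the subgroup is trivial on $\cM_p$, then its twist by some
boundary divisor is trivial on $\overline\cM_p$. The trivialising section
lifts, by cohomology and base change.
\end{proof}

\begin{cor}\label{cor: horizontal}
Every regular function on $\cM$ is constant. If $D\subset\cM$ is a prime
divisor then $h(D_p)=\IH_p$.
\end{cor}

\begin{proof}
The reduction of a regular function is constant on $\cT$, so it is of the
form $f\circ h$. Its degree is bounded, and so $f$ is constant by
Proposition \ref{prop: degree}. Suppose $h(D_p)\ne\IH_p$. The fibres of $h$
are irreducible of dimension $g$, so $D_p$ is the preimage of a
hypersurface, and a positive multiple of it is principal. By Lemma
\ref{lem: pic} the same holds for $D$. This contradicts the first claim.
\end{proof}

\section{The Torelli theorem}

We can now prove Theorem \ref{thm: torelli}. One direction is contained in
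Lemma \ref{lem: standard}. For the other, let
$\phi:\cM\dashrightarrow\cM'$ be an isomorphism in codimension one.

\begin{prop}\label{prop: sigma}
There is a birational map $\sigma:Y\dashrightarrow Y'$ over $\IK$, with
$\sigma^*\omega'=\pm\omega$, inducing a birational map
$\IH\dashrightarrow\IH'$ on spectral curves, such that
$h'\circ\phi_p=\sigma_p\circ h$.
\end{prop}

\begin{proof}
The coordinates of $h'\circ\phi_p$ extend to regular functions on $\cM_p$,
so they are constant on $\cT$. The same applies to the inverse. Hence
$h'\circ\phi_p=f_p\circ h$ for a birational map
$f_p:\IH_p\dashrightarrow\IH_p'$. The coordinates of $h'\circ\phi_p$ have
degree $O(p)$. So by Proposition \ref{prop: degree} the $f_p$ have bounded
degree, as do their inverses, and they come from a birational map $f$ over
$\IK$. Use it to identify the function fields of the two bases.

On generic fibres $\phi_p$ is a birational map $\cT\dashrightarrow\cT'$
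between torsors under abelian varieties. It is therefore an isomorphism,
equivariant for some $K$-isomorphism $\Jac\Si_K\to\Jac\Si_K'$. By
Proposition \ref{prop: generic} this preserves the principal polarisations.
The precise form of Torelli's theorem, valid over any field \cite{Serre2},
says that it equals $\pm\tau_{p*}$ for a $K$-isomorphism
$\tau_p:\Si_K\to\Si_K'$. The sign is the same for almost all $p$.

The scheme of isomorphisms between the two families of curves is finite
over an open subset of $\IH$, as $g\ge2$. The $\tau_p$ single out
components of its reductions, so they come from one of its components over
$\IK$. This gives a birational map $\tau:\cC\dashrightarrow\cC'$ covering
$f$.

Comparing the classes of the torsors $\cT\cong\cT'$, we find that $\delta$
kills the class of $\tau^*(y'dz')\mp y\,dz$. By Corollary
\ref{cor: brauer},
\begin{equation}\label{eq: beta}
\tau^*\omega'=\pm\omega+\beta
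\end{equation}
on $\cC$, where $\beta$ is a rational two-form pulled back from $\IH$.

We claim that $\beta=0$. We are now in characteristic zero. A prime divisor
$D$ on the generic curve is a multisection of $\cC\to\IH$, so there is a
two-form $\Tr_D\omega$ on $\IH$. Extend this additively in $D$. It vanishes
on principal divisors. Indeed the trace of $\omega$ along a finite map from
the generic curve to $\IP^1$ is regular along that $\IP^1$, so it is pulled
back from $\IH$, and its restrictions to $0$ and $\infty$ agree. It also
vanishes on the divisor cut by $E_k$, because that divisor maps to a curve
in $Y$. By Proposition \ref{prop: generic} it vanishes for every $D$. Now
take the trace of \eqref{eq: beta} along the divisor cut by $E_k'$. This
gives $m_k'\beta=0$.

Thus $\tau$ matches the kernels of $\omega$ and $\omega'$. These are
tangent to the fibres of $\cC\to Y$ and $\cC'\to Y'$, which are affine
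spaces. So $\tau$ descends to the required map $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torelli}]
Decompose $\sigma$ as in Proposition \ref{prop: surfisos}. The factors of
types S2 and S3 are determined by choices of nodes, and so are twists of
standard maps over $\IK_0$. The last factor is an affine map of determinant
$\pm1$ between two arrangements of lines, both defined over the image of
$\IK_0$ under $x\mapsto(x^p)_p$. There are at least three lines, not all
parallel, so there are only finitely many such maps. Hence this one is
defined over that image, and it too is a twist.

Composing $\phi$ with standard maps and using Lemma \ref{lem: standard}, we
may now assume that the two twisted data are equal and that
$h'\circ\phi_p=h$. The original data then have the same lines, graph and
dimension vector, and $\xi_k'-\xi_k$ reduces into $\IF_p$. We will show
that $\phi$ is a Schlesinger transformation.

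The automorphism of $\Jac\Si_K$ induced by $\phi_p$ is $\pm1$. It cannot be
$-1$, for then $2\delta[y\,dz]$ would vanish. Choose integers congruent to
the $\xi_k'-\xi_k$ modulo $p$. The corresponding Schlesinger transformation
is an isomorphism between the two $\bPic$-torsors of Proposition
\ref{prop: h}. So it differs from $\phi_p$ by an element of $\bPic(K)$.
This group equals $\Pic\Si_K$, since there is a divisor of degree one, and
so it is generated by the $E_k$. By part 3) of Proposition \ref{prop: h},
\[
\phi_p=S_{n(p)}\qquad\text{for some }n(p)\in\IZ^{\wh I}\text{ with }
n(p)\equiv\xi'-\xi\pmod p.
\]
Moreover $\sum n_k(p)m_k=0$, because $\phi_p$ preserves the degree.

It remains to see that $n(p)$ is independent of $p$. The line bundle
$\phi^*\Theta\otimes\Theta^{-1}$ extends over $\cM$, and by
\eqref{eq: theta} its reduction is that of $\cL_{n(p)}$. By Lemma
\ref{lem: pic} it is isomorphic to $\cL_{n(p)}$ on $\cM$ itself. The map
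$n\mapsto\cL_n$ is injective, by part 4) of Proposition \ref{prop: h}. So
$n(p)$ equals a fixed $n$ for almost all $p$. Therefore $\xi'=\xi+n$ and
$\phi=S_n$.
\end{proof}

\section{Isomonodromy}

Now let the times vary, and write $\cM_\IB\to\IB$ for the family of spaces
$\cM_t$. The isomonodromy connection on it is complete. That is, parallel
transport along any path in $\IB$ is a biholomorphism between the fibres,
obtained by keeping the Stokes data fixed (\cite{smid} \S7, \cite{gbs}
\S10). This is the geometric form of the Painlev\'e property, and it is the
reason for working with $\cM$ rather than $\cM^*$.

On $\cM^*\times\IB$ the connection is spanned by vector fields
$\partial/\partial t_i+X_i$, with $X_i$ vertical.

\begin{lem}\label{lem: nontrivial}
If $\wh\cG$ is not a star with three arms, then some $X_i$ is nonzero.
\end{lem}

\begin{proof}
Otherwise parallel transport is both biholomorphic and birational, so all
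the varieties $\cM_t$ are isomorphic. By Theorem \ref{thm: torelli} all the
arrangements of lines parameterised by $\IB$ are then equivalent under S1
and S3. If $\wh\cG$ is not a star this is false, because the lines bound a
triangle or a parallelogram whose area varies. For a star with at least
four arms it is false because the cross-ratios of the poles vary.
\end{proof}

\subsection{Invariant divisors}

\begin{prop}\label{prop: nodiv}
Suppose the parameters are very general and $\wh\cG$ is not a star with
three arms. Then no divisor in $\cM_\IB$ is tangent to the isomonodromy
connection.
\end{prop}

\begin{proof}
We degenerate to the Hitchin system. Let $\cX\to\IB\times\IA^1$ be the
moduli space of stable $\hbar$-connections, defined by replacing $d$ by
$\hbar d$ in \eqref{eq: local}. It is smooth over $\IB\times\IA^1$, as in
Proposition \ref{prop: M}. On rescaling $z$ by $\hbar^{1/2}$, the fibre at
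$\hbar\ne0$ becomes the space $\cM$ with times $\hbar^{-1/2}t$ and
parameters $\bla/\hbar$. The fibre at $\hbar=0$ is a space of Higgs
bundles. It is fibred in compactified Jacobians over the base $\IH$ of the
original (untwisted) datum.

Let $\Pi_i$ be the horizontal formal projector at $\infty$ onto the block
with irregular part $(a_jz+t_i)dz$. Regluing $\cV$ at $\infty$ by
$1-\epsilon z\Pi_i$, where $\epsilon^2=0$, changes $t_i$ to
$t_i+\epsilon\hbar$. This defines a regular vector field $v_i$ on $\cX$.
For $\hbar\neq0$ these fields span the isomonodromy connection, and on
trivial bundles $v_i=\hbar\,\partial/\partial t_i+X_i$ (cf.\ \cite{slims}
\S6 and the homogeneous equations of \S8.4 there). At $\hbar=0$ the
regluing does not change the spectral curve, so $X_i$ is a
translation-invariant field on each smooth Jacobian.

Suppose there is an invariant divisor. As the parameters are very general,
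there is an isomorphism of fields $\IC\to\overline{\IC(\hbar)}$ fixing
$\ba$ and taking $\bla$ to $\bla/\hbar$. Transport the divisor by it and
take the closure of its image in $\cX$. We obtain a prime divisor
$D\subset\cX$ which dominates $\IB\times\IA^1$ and is tangent to all the
$v_i$. Fix a general $t$, and from now on let $\cX$ and $D$ denote the
parts over $t$. Put $D_0=D\cap\{\hbar=0\}$. This is a divisor, possibly
empty, tangent to the $X_i$.

First, $D_0$ does not dominate $\IH$. If it did, it would cut a nonzero
effective divisor on the generic fibre, which would be ample by Proposition
\ref{prop: generic}. An ample divisor on a complex abelian variety has
finite stabiliser, so it is tangent to no nonzero invariant field. This
contradicts Lemma \ref{lem: nontrivial}.

We will now see, by reducing modulo $p$, that $D_0$ does dominate $\IH$.
Let $h$ be the map from $\cX_p$ to an affine space given by $\hbar$ and the
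coefficients of the characteristic polynomial of
$(-\nabla_{\partial_z})^p$. Over the local ring at $\hbar=0$ this map is
proper, by the same lattice argument as in Proposition \ref{prop: h}. (A
limit at $\hbar=0$ is stable because its spectral curve is integral.) Apply
Corollary \ref{cor: horizontal} to the geometric generic fibre, adjoining
$\hbar$ to the transcendence basis. It shows that $D_p$ and $\cX_p$ have
the same image over the generic value of $\hbar$. As $h(D_p)$ is closed and
$\cX_p$ is flat over $\IA^1$, they have the same image at $\hbar=0$ too.
But at $\hbar=0$ the map $h$ is the Hitchin map followed by Frobenius. So
the reductions of $D_0$ dominate the Hitchin base, and hence so does $D_0$.
This is a contradiction.
\end{proof}

\subsection{Correspondences}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Shrink $\IS$ so that it is smooth over both spaces of times, and let
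$\cM_\IS,\cM_\IS'$ be the pulled-back families. Neither contains an
invariant divisor. Indeed such a divisor would be tangent to the fibres of
$\cM_\IS\to\cM_\IB$, so the closure of its image would be an invariant
divisor in $\cM_\IB$. Thus any invariant proper closed subset has
codimension at least two, and by completeness this holds in each fibre.

Replace $\Gamma$ by its closure in $\cM_\IS\times_\IS\cM_\IS'$. Both
connections are complete, so parallel transport preserves $\Gamma$ and
commutes with the two projections. Let $U\subset\cM_\IS$ be the largest
open set over which $\Gamma$ is finite and \'etale. It is Zariski open and
dense, and it is invariant. Define $U'$ similarly. The points of $U$ which
correspond to some point outside $U'$ also form an invariant proper closed
subset, and likewise with the roles exchanged.

The complement of $U_s$ in the simply-connected manifold $\cM_s$ has
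codimension at least two. So $U_s$ is simply-connected and the covering is
trivial over it. The same holds for $U_s'$. Hence for general $s$ each
component of $\Gamma_s$ is the graph of a birational map, which by the
previous paragraph is an isomorphism in codimension one. Theorem
\ref{thm: torelli} shows that it is standard.

The conditions in the second statement are now necessary, by the effect of
S1--S4 on the data. They are sufficient because these operations respect
isomonodromy, and any M\"obius transformation of the slopes is induced by
linear maps of determinant $1$ and of determinant $-1$.
\end{proof}

\section{Examples}

The parameters are taken to be very general in each case.

\subsection{Schlesinger and Garnier}
Consider Fuchsian systems of rank $r\ge2$ with $n\ge4$ poles, each residue
having distinct eigenvalues, and exclude Painlev\'e VI, where
$(r,n)=(2,4)$. The graph is a star with $r$ at the centre and $n$ arms
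labelled $r-1,\dots,1$. At the central node
$(\bd,\eps_0)=2r-n(r-1)<0$, so the datum is minimal and $W_\bd$ merely
permutes the eigenvalues at each pole. Thus $r$ and $n$ are invariants of
the nonlinear equations. Their only algebraic B\"acklund transformations
come from permuting poles and eigenvalues, dualising, scalar twists and
Schlesinger transformations. In particular Okamoto's symmetry of Painlev\'e
VI, the reflection at the central node, has no analogue preserving any of
these families of systems.

\subsection{Higher Painlev\'e systems}
Here $\wh\cG$ is an affine diagram of type $A_2$, $A_3$ or $D_4$ with one
extra node $e$ joined to its extending node. The dimension vector is
$n\delta+\eps_e$, where $\delta$ is the minimal imaginary root, and the
order is $2n$ (\cite{slims} \S11). This is minimal for $n\ge2$. The group
$W_\bd$ is the finite Weyl group of the same type, except that for $n=2$ it
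also contains the reflection at $e$. So the systems of order four have one
symmetry that the later members of each sequence lack.

\subsection{Complete graphs}
Take $N\ge4$ lines with distinct slopes, no legs, and $\bd=(1,\dots,1)$.
The order is $(N-1)(N-2)$ and $W_\bd$ is trivial. The configuration of the
$N$ slopes, up to M\"obius transformations, is an invariant. So with the
graph and $\bla$ fixed there are still $N-3$ continuous moduli of
inequivalent systems.

\appendix

\section{One-forms and Brauer classes}\label{apx}

Let $F$ be a function field over $\Bbbk_p$, and let $\mathsf C$ be the
Cartier operator on closed one-forms. There is an additive map
$\alpha\mapsto[\alpha]$ from $\Omega^1_F$ onto the $p$-torsion of $\Br F$,
functorial in $F$, whose kernel is
\[
\{\,\eta-\mathsf C\eta\mid d\eta=0\,\}
\]
(Kato's theorem, see \cite{GS} \S9.2). It takes $v\,d\log w$ to the cyclic
algebra $[v,w)$, up to a sign which we are free to choose. In the Weyl
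algebra one has $(z\partial)^p-z\partial=z^p\partial^p$. So with the
appropriate sign, the class of the Weyl algebra over its centre is that of
the form $y\,dz$.

\begin{lem}\label{lem: brauer}
Let $\alpha$ be a rational one-form on a rational variety over $\IK$. If
$[\alpha_p]=0$ for almost all $p$, then $d\alpha=0$.
\end{lem}

\begin{proof}
We may work on a projective space. Write
$\alpha_p=\eta_p-\mathsf C\eta_p$ with $\eta_p$ closed. We first arrange
that the $\eta_p$ have bounded degree. Suppose $\eta_p$ has a pole of order
$n$ along a prime divisor with local equation $f$. Then $\mathsf C\eta_p$
has a pole of order at most $\lceil n/p\rceil$ there. So if $n\ge2$, the
form $\alpha_p$ also has a pole of order $n$.

Suppose instead that $n=1$. Being closed, $\eta_p$ is then logarithmic and
its residue has zero differential. So $\eta_p=v^p\,d\log f+\eta'$ with $v$
and $\eta'$ regular along the divisor. If $\alpha_p$ is regular there, then
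$v^p=v$ on the divisor and the residue lies in $\IF_p$. If the divisor is
not the hyperplane at infinity, take $f$ to be a polynomial and subtract
this multiple of $d\log f$ from $\eta_p$. This removes the pole without
changing $\alpha_p$, and adds at most a simple pole at infinity.

The polar divisor of $\eta_p$ is now bounded by that of $\alpha_p$ plus a
hyperplane. So the $\eta_p$ come from a closed rational form $\eta$ over
$\IK$. In characteristic zero any such form on a projective space can be
written $\eta=df_0+\sum c_i\,d\log f_i$ with constants $c_i$. Hence
$\mathsf C\eta_p=\sum c_i^{1/p}d\log f_i$ is closed, and so is $\alpha_p$.
\end{proof}

\begin{cor}\label{cor: brauer}
Let $\alpha$ be a rational one-form on $\cC$ over $\IK$. Suppose that for
almost all $p$ the class $[\alpha_p]$ lies in $\Br\Si_K$ and is killed by
$\delta$. Then $d\alpha$ is the pull-back of a rational form on $\IH$.
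\end{cor}

\begin{proof}
By \eqref{eq: HS} the class comes from $\Br K$. So its pull-backs along the
two projections $\pi_1,\pi_2$ from $\cC\times_\IH\cC$ agree. This variety
is rational by Proposition \ref{prop: generic}, and Lemma \ref{lem: brauer}
gives $\pi_1^*d\alpha=\pi_2^*d\alpha$. Contracting with a vector tangent to
the first curve shows that $d\alpha$ involves only differentials of
functions on $\IH$. The same equality then shows that its coefficients are
constant on the fibres.
\end{proof}

\end{document}
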